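# Prediction, reflection and μ-complete Souslin trees on μ⁺

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

Let μ = μ^{<μ} be uncountable and 2^μ = μ⁺. We obtain a μ-complete Souslin tree on μ⁺ from a stationary set of ordinals of cofinality < μ which may reflect, provided its reflections at cofinality μ do not carry a weak form of diamond. The prediction principle we use has ladders of order type μ, and it also follows from Rinot's square hypothesis. Some assumption beyond GCH is needed: after a totally indescribable cardinal is collapsed to μ⁺, all Aronszajn trees on μ⁺ can be specialized without adding subsets of μ.

**Introduction** Assume μ = μ^{<μ} and 2^μ = μ⁺. Gregory [G] built a Souslin tree on μ⁺ from a non-reflecting stationary set of ordinals of cofinality < μ. Kojman and Shelah [KjSh] made the tree μ-complete. They asked whether GCH alone suffices, and whether two stationary sets without simultaneous reflection do. Rinot [R1] obtained the tree from □(μ⁺). In [R2] he found a square hypothesis that generalizes both □(μ⁺) and non-reflection.

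We first build the tree from a principle LP(μ) about ladders of order type μ (Theorem 2). The clubs in [KjSh] and [R2] may be much longer. A descent argument (Theorem 3) yields LP(μ) from a weakening of non-reflection, and also from Rinot's hypothesis (Theorem 4). For example, under GCH the failure of club guessing on ω₁ gives an ℵ₁-complete Souslin tree on ℵ₂ (Corollary 5). The short ladders also improve a theorem of Hayut, Rinot and You (Remark 6). Iterating counterexamples is the method of [KjSh]. Playing reflection against a reflected diamond goes back to Shelah's theorem on saturated non-stationary ideals; see [R3].

Theorem 7 shows that GCH alone does not suffice. Laver and Shelah [LvSh] specialized all ℵ₂-Aronszajn trees with CH and 2^{ℵ₁} > ℵ₂. The version with GCH was announced in a preprint of Asperó and Golshani [AG], from the weaker assumption of a weakly compact cardinal. We claim no priority for that consistency statement, and we have neither used nor verified their proof. Their iteration adds subsets of ω₁. Ours adds no subsets of μ, and so is a higher analogue of the constructions of Jensen and Shelah at ℵ₁ [DeJo], [Sh-f]. The use of promises comes from those constructions, and the splitting of branches from [LvSh].

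We do not settle the question about two stationary sets.

**1. Notation:** (1) μ is regular and uncountable, and λ = μ⁺. E_μ and E_{<μ} are the sets of limit ordinals below λ of cofinality μ and < μ. As usual, acc C and nacc C are the accumulation and non-accumulation points of C. For β ∈ nacc C put β⁻ = sup(C∩β). A tree is *μ-complete* if its increasing sequences of length < μ have upper bounds.

(2) The *height* of a pair (α,ν) is α. A *target* is a set Y ⊆ λ×λ whose heights are unbounded in λ. A *ladder at* δ ∈ E_μ is a set L ⊆ δ×λ with fewer than μ pairs of height below each β < δ. It *hits* Y if the heights in L∩Y are cofinal in δ. **LP(μ)** says that there are ladders ⟨L_δ : δ ∈ E_μ⟩ such that every target is hit by one of them.

(3) A set T ⊆ μ carries a *club diamond* if there is ⟨B_i : i ∈ T⟩ such that every club of μ contains a club C with B_i = C∩i for stationarily many i ∈ T. For S ⊆ λ and δ ∈ E_μ, put S^δ = {i < μ : η(i) ∈ S}, where η is increasing, continuous and cofinal in δ. Modulo non-stationary sets this does not depend on η.

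In items 2–6 we assume μ = μ^{<μ} and 2^μ = λ. Then ♦(S) holds for every stationary S ⊆ E_{<μ} ([G], [Sh 922]).

**2. Theorem** LP(μ) implies that there is a μ-complete Souslin tree on λ.

**Proof:** We build T ⊆ ^{<λ}2 by levels of size ≤ μ, so that each node extends to all higher levels. At successor levels take both successors. At levels in E_{<μ} take all branches. Once T↾α is built, list its subsets as ⟨A^α_ν : ν < λ⟩.

Let δ ∈ E_μ. Choose a club Z ⊆ δ of order type μ containing the heights of L_δ. For x ∈ T↾δ, build a branch b_x through x by visiting the levels in Z above x, taking unions at accumulation points.

A point α ∈ Z of cofinality μ is isolated in Z. Before moving up to such a level α, extend the current node successively past a member of each A^α_ν that is a maximal antichain of T↾α and has (α,ν) ∈ L_δ. There are fewer than μ such sets, so we stay below α. Put T_δ = {b_x : x ∈ T↾δ}.

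Let A be a maximal antichain of T. The pairs (α,ν) such that α ∈ E_μ and A^α_ν = A∩(T↾α) is maximal in T↾α form a target. If L_δ hits it, every node of T_δ lies above a member of A, so A ⊆ T↾δ. Since T splits, it is Souslin. ⊣ 2

**3. Theorem** Let S ⊆ E_{<μ} be stationary. Suppose that 𝒟 and ⟨η_D : D ∈ 𝒟⟩ satisfy:

(a) Each D ∈ 𝒟 is a club in a member of E_μ, and at most μ members of 𝒟 have the same supremum. If δ ∈ E_μ ∩ acc D, then D∩δ ∈ 𝒟.

(b) η_D ⊆ D is a club in sup D of order type μ.

(c) Whenever G ⊆ S is stationary and u(D) < sup D for all D ∈ 𝒟, there are D ∈ 𝒟 and γ ∈ G∩D with u(D) < γ, such that γ ∉ η_{D′} for every initial segment D′ ∈ 𝒟 of D, including D itself.

*Then* LP(μ) holds.

**Proof:** Suppose not. By ♦(S), fix ⟨A^n_γ : γ ∈ S, n < ω⟩ such that for any subsets Y_n of λ×λ, stationarily many γ ∈ S have A^n_γ = Y_n∩(γ×γ) for all n. If the heights of A^n_γ are cofinal in γ, let B^n_γ be a subset of size < μ with the same property. Otherwise let B^n_γ = ∅.

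We define targets Y_n and functions u_n on 𝒟 by recursion. For β ∈ D ∈ 𝒟, let F_n(D,β) be the closure of {β} under the following steps from a point β′:

- Pass to max(D∩β′), if it exists.
- If β′ ∈ E_{<μ} ∩ acc D, pass to any member of a fixed cofinal subset of D∩β′ of size < μ.
- If β′ ∈ E_μ ∩ acc D and m < n, pass to min(D∖u_m(D∩β′)).

Then |F_n(D,β)| < μ. Let L^n_D consist of the members of B^n_γ of height > β⁻, for β ∈ nacc η_D and γ ∈ S∩F_n(D,β). This is a ladder at sup D.

For each δ ∈ E_μ, a diagonal union gives one ladder at δ containing a tail of every L^n_D with sup D = δ. Let Y_n be a target hit by none of these ladders. Let u_n(D) < sup D bound the heights in L^n_D∩Y_n.

Put u = sup_n u_n. Let G be the stationary set of γ ∈ S such that, for all n, A^n_γ = Y_n∩(γ×γ) and this set has heights cofinal in γ. Take D and γ from (c). Replace D by its shortest initial segment in 𝒟 that has supremum above γ and satisfies u_n(D) < γ for all n.

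Since γ ∉ η_D, there is β ∈ nacc η_D with β⁻ < γ < β. From any β′ ∈ D∩(γ,β], one of the three steps leads into D∩[γ,β′). For the third step this is the minimality of D, which gives some m with u_m(D∩β′) ≥ γ. So we reach γ from β in finitely many steps, and γ ∈ F_n(D,β) for some n. Then the heights in L^n_D∩Y_n are cofinal in γ, contradicting u_n(D) < γ. ⊣ 3

**4. Theorem** Each of the following implies LP(μ).

(a) There is a stationary S ⊆ E_{<μ} such that S^δ carries no club diamond, for every δ ∈ E_μ.

(b) The principle ⊠*(λ) of [BR] holds. That is, for limit α < λ there are non-empty families 𝒞_α of at most μ clubs of α, such that:

- C∩β ∈ 𝒞_β whenever C ∈ 𝒞_α and β ∈ acc C;
- for every cofinal X ⊆ λ there is α with sup(X∩nacc C) = α for all C ∈ 𝒞_α.

**Proof:** (a) Fix a diamond sequence ⟨A_γ : γ ∈ S⟩ for subsets of λ×λ. Given δ ∈ E_μ, take η as in 1(3) and a bijection e : μ → δ×δ. For Y ⊆ δ×δ, let C(Y) be the set of limit i < μ such that for every k < i there is k′ ∈ (k,i) with e(k′) ∈ Y of height > η(k). If the heights of Y are cofinal in δ, this is a club.

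Put B_i = C(A_{η(i)})∩i for i ∈ S^δ. For each k < μ, choose a club witnessing that ⟨B_i∖(k+1) : i ∈ S^δ⟩ is not a club diamond. Let C be the diagonal intersection of these clubs, and put

L_δ = {e(k′) : the height of e(k′) exceeds η(sup(C∩k′))}.

This is a ladder. Suppose that Y ⊆ δ×δ has cofinal heights, and that A_γ = Y∩(γ×γ) on a stationary subset of S∩δ. Then B_i = C(Y)∩i for stationarily many i. So no tail of C(Y) lies in C. For each large i ∈ C(Y)∖C, apply the definition of C(Y) with k = sup(C∩i). This gives a member of L_δ∩Y above η(k). Hence L_δ hits Y.

If these ladders hit every target, we are done. Otherwise let Y be a target that they miss. Let S′ be the set of γ ∈ S such that A_γ = Y∩(γ×γ) has heights cofinal in γ. Then S′ is stationary and reflects at no δ ∈ E_μ. Apply Theorem 3 to S′ and 𝒟 = E_μ, viewing each ordinal as a club in itself and choosing η_δ disjoint from S′. Clause (c) is Fodor's lemma.

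(b) Choose C_α ∈ 𝒞_α, and put C_0 = ∅ and C_{α+1} = {α}. Define closed sets by C^0_δ = C_δ and

C^{n+1}_δ = C_δ ∪ ⋃{C^n_β∩(β⁻,β) : β ∈ nacc C_δ}.

For each n and γ there are at most μ sets C^n_δ∩γ. For n = 0 this follows from coherence. The set C^{n+1}_δ∩γ is determined by C_δ∩γ and C^n_β∩γ, where β = min(C_δ∖γ) if this exists.

Let 𝒟 consist of the initial segments of the sets C^n_δ that are clubs in members of E_μ. Choose η_D ⊆ acc D, and let S = E_{<μ}. We verify 3(c).

Given G and u, Fodor's lemma gives ε and unboundedly many δ ∈ E_μ with u(C^n_δ) < ε for all n. Take α as in (b) for X = G∖ε.

For every δ ≥ α, some C^n_δ agrees with a member of 𝒞_α on a final segment of α. This is clear if α = δ or α ∈ acc C_δ. Otherwise it follows by induction from the same statement for min(C_δ∖α).

Choose δ > α as above. Then some γ ∈ G∖ε is an isolated point of some D = C^n_δ, and so γ lies in no η_{D′}. ⊣ 4

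**5. Corollary** Each of the following implies LP(μ), and hence gives a μ-complete Souslin tree on μ⁺.

(1) Some stationary S ⊆ E_{<μ} has no reflection at cofinality μ that carries a club diamond. In particular, it suffices that S has no reflection at cofinality μ.

(2) μ = θ⁺ with θ regular, and there is no club guessing ladder system on {i < μ : cf i = θ}.

(3) There is a sequence ⟨𝒞_α⟩, coherent as in 4(b), with |𝒞_α| < μ for stationarily many α ∈ E_{<μ}, such that no club D ⊆ λ has D∩α ∈ 𝒞_α for all α ∈ acc D.

**Proof:** (1) is Theorem 4(a). For (2), take S = {γ < λ : cf γ = θ}, and note that cofinal subsets of the sets B_i of a club diamond guess clubs. By [R2, Theorem 2.4], (3) implies ⊠*(λ). ⊣ 5

**6. Remark** LP(μ) gives clubs c_δ ⊆ δ of order type μ, for δ ∈ E_μ, such that every cofinal X ⊆ λ has sup(X∩nacc c_δ) = δ for stationarily many δ. To see this, let the pairs (α,ν) with α ∈ E_μ code the cofinal subsets of α. Into the gap of Z below α, insert one isolated point from each of the fewer than μ sets coded in L_δ at height α, and close up.

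Together with all clubs of order type < μ at the other limit ordinals, these clubs witness ⊠*(λ). So ⊠*(λ) and LP(μ) are equivalent.

They also satisfy the hypothesis of [HRY, Theorem 3.1] with both the order type bound and the completeness equal to μ. For μ = ℵ₁, each clause of Corollary 5 therefore gives an ℵ₁-complete Souslin tree on ℵ₂ that forces □_{ω₁}. From a non-reflecting set, [HRY, Theorem D] obtains one tree forcing □_{ω₁}, and an ℵ₁-complete tree forcing □(ω₂).

We now show that Corollary 5 needs a hypothesis beyond cardinal arithmetic.

**7. Theorem** Assume GCH, and let κ > μ be totally indescribable. After the Levy collapse of κ to μ⁺, there is a <μ-closed forcing that preserves cardinals and GCH, adds no μ-sequences of ordinals, and makes every Aronszajn tree on μ⁺ special.

**Discussion** For each tree we add a sparse set of levels on which the second coordinate of a node almost specializes the tree. Master conditions are built one coordinate at a time, each from a coordinate of the collapse that is generic over the preceding data. The main point, Lemma 7.4, is that the result is generic for all coordinates jointly.

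**Proof:** Let ℂ be the product, with supports of size < μ, of the posets ^{<μ}V_ζ for μ ≤ ζ < κ. This is our form of the collapse. Write ℂ_ζ = ℂ↾ζ. Let G be generic and W = V[G].

"Inaccessible" always refers to V. For inaccessible ζ ∈ (μ,κ], the model V[G↾ζ] satisfies GCH and ζ = μ⁺, and each member of its H(ζ) has a ℂ_ζ-name in V_ζ.

If the i-th entry of the ζ-th generic sequence is a ℂ_ζ-name, let z_ζ(i) be its value. Otherwise let z_ζ(i) = ∅.

From now on, the ν-th level of a tree is {ν}×μ. Any Aronszajn tree takes this form after we pass to μ disjoint copies.

**7.1 Definition** Let T be a κ-Aronszajn tree in an extension of W with no new μ-sequences.

For ν < γ and J ⊆ μ, call ν *(γ,J)-free* if no node of {ν}×J lies below a node of {γ}×J.

Let a be cofinal in γ, where cf γ = μ, and let ⟨γ_i : i < μ⟩ be increasing, continuous and cofinal in γ. Call a *ζ-safe* if for club many i the following holds: if z_ζ(i) is a set J ∈ [μ]^{<μ}, then every ν ∈ a∖γ_i is (γ,J)-free.

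A *stem* is a bounded subset of κ∖{0} that contains its limit points of cofinality μ and none of its other limit points.

Let a′ end-extend the stem a, and let C ⊆ κ be a club. Then a′ *obeys C above a* if each ν ∈ a′∖a satisfies:

- if sup(a′∩ν) < ν, then C meets the interval (sup(a′∩ν), ν];
- otherwise, a′∩ν is ζ-safe for some inaccessible ζ < κ with ζ ≥ min(C∖(ν+1)).

The poset Q(T) consists of pairs (a,𝒞), where a is a stem and 𝒞 is a set of at most μ clubs. Put (a′,𝒞′) ≤ (a,𝒞) if a′ end-extends a, 𝒞′ ⊇ 𝒞, and a′ obeys each C ∈ 𝒞 above a.

Unions give greatest lower bounds to descending sequences of length < μ. The union A of the generic stems is unbounded in κ, and obeys each club of the ground model above some stem.

In W, iterate the posets Q(Ṫ_α), α < κ⁺, with supports of size ≤ μ. The Ṫ_α are names for Aronszajn trees, chosen by the usual bookkeeping; such trees exist by Specker's theorem. We identify names that are forced to be equal.

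The posets ℙ_α are <μ-closed, with coordinatewise greatest lower bounds. For a generic H, write H_ξ, T_ξ and A_ξ for the corresponding filters, trees and sets. Call p *flat* if each p↾ξ decides the stem of p(ξ). The following is proved by induction, along with the definition of the iteration.

**7.2 Lemma** For α < κ⁺, the poset ℙ_α adds no μ-sequences of ordinals, and its flat conditions are dense.

We first derive the theorem. Flat conditions whose stems agree on their common support are compatible. As κ^μ = κ, every ℙ_α with α ≤ κ⁺ has the κ⁺-chain condition, and we may take ℙ_α ⊆ H(κ⁺). So ℙ_{κ⁺} adds no μ-sequences, preserves cardinals and GCH, and treats every Aronszajn tree of the final model.

Let T = T_ξ. Remove from A_ξ the stem of a generic condition with 𝒞 ≠ ∅. Call the remainder A, and let D be its closure. Colour T↾D as follows:

- For ν ∈ A, put c(ν,j) = j.
- For t on a level ν ∈ D∖A, let c(t) be the least k < μ such that c(t↾ν′) ≤ k for cofinally many ν′ ∈ A∩ν. This exists because cf ν < μ.

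Suppose some t has μ predecessors of one colour k. Let γ be the supremum of the levels of the first μ of them. Then γ ∈ A, and c(t↾ν) ≤ k for cofinally many ν ∈ A∩γ.

Write t↾γ = (γ,j) and J = (k+1)∪{j}. Since ℂ∗ℙ_{κ⁺} is <μ-closed, a fusion of length ω shows that {i : z_ζ(i) = J} is stationary for every ζ. So A_ξ∩γ is not ζ-safe for any ζ, a contradiction.

Assign to t its colour and the order type of its predecessors of that colour. This specializes T↾D. Since D is a club, and there are at most μ nodes between consecutive levels of D, the tree T is special.

It remains to prove 7.2. In 7.3–7.6 we work at an inaccessible δ ∈ (μ,κ). Put W̄ = V[G↾δ] and R = ℂ↾[δ,κ). Until the end of 7.6, ⟨ℙ_β : β ≤ α⟩, with α < δ⁺, denotes an iteration in W̄ defined as above with δ in place of κ. We assume that each ℙ_β with β < α adds no μ-sequences and has the δ⁺-chain condition.

**7.3 Definition** Work in an R-extension of W̄. A *run* x of length β ≤ α consists of a condition p₀ ∈ ℙ_β and *inputs* (ζ_η,U_η), η < β. The ζ_η are increasing inaccessibles in (δ,κ), and each U_η is a tree of height δ+1. For every η < β we require:

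- x↾η and U_η belong to V[G↾ζ_η];
- the set g_η, computed below from x↾η, is ℙ_η-generic over W̄, and U_η↾δ = Ṫ_η^{g_η}.

There are three kinds of *commands*: "activate η", "move r" with r ∈ ℙ_α, and sets J ∈ [μ]^{<μ}. Code them so that the kinds are distinct. The set ∅ is the *idle* command. Every command has a name in V_{δ⁺}.

At each time i < μ, a coordinate η < β has a *state* q_η(i) ∈ Q(Ṫ_η^{g_η}) and a set J_η(i) ∈ [μ]^{<μ}. It is either active or inactive. At time 0 it is inactive, with state p₀(η)^{g_η} and J_η(0) = ∅. At limit times we take greatest lower bounds and unions, and η is active if it was active earlier.

The *channel* of η at time i is ζ_η if η is active. Otherwise it is

sup({δ⁺} ∪ {ζ_ξ+1 : ξ < η is active at time i}).

Coordinate η reads z_ζ(i) on its channel ζ, and acts as follows.

- On "activate η" it becomes active.
- On a set J, if it is active, it adds J to J_η.
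- On "move r" it adopts the state r(η)^{g_η}, provided this extends its state and each new member of the stem is (δ,J_η(i))-free in U_η.

In all other cases nothing changes. Each channel activates at most one coordinate at a time, so fewer than μ coordinates are active at any time. Finally, put

g_β = {p ∈ ℙ_β : there is i such that q_η(i) ≤ p(η)^{g_η} for all η < β}.

**7.4 Lemma** For every run of length β ≤ α, the set g_β is ℙ_β-generic over W̄, and every coordinate becomes active.

We need some preparation.

**7.5 Definition** A *snapshot* σ ∈ W̄ of length β consists of:

- a condition s ∈ R, an R-name ẋ, a time i, a condition p ∈ ℙ_β and a set I ⊆ β;
- for each ξ ∈ I, an ordinal ζ_ξ, a set J_ξ, and R↾ζ_ξ-names ẋ_ξ and U̇_ξ.

All sequences in s must have length ≤ i, and s must force:

- ẋ is a run of length β;
- at time i, the active set is I, and each η < β has state p(η)^{g_η};
- for ξ ∈ I, the input at ξ is (ζ_ξ,U̇_ξ), ẋ↾ξ = ẋ_ξ, and J_ξ(i) = J_ξ.

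We write s^σ, p^σ, I^σ when necessary. Put σ′ ≤ σ if s′ ≤ s, i′ ≥ i, I′ ⊇ I, the name ẋ and the old ζ_ξ, ẋ_ξ, U̇_ξ are retained, and p′(η) ≤ p(η) is forced outright for every η.

For j ∈ J_ξ, let ḃ_j name the branch below (δ,j) in U̇_ξ. These are the *branches at ξ*. A snapshot *decides them up to γ* if it forces each ḃ_j∩((γ+1)×μ) to equal a specified set in W̄.

We use four operations.

*Density.* Suppose s forces that ẋ is a run. Interleave ω extensions of s with increasing times, each time exceeding the lengths in the preceding condition. Let each extension decide p₀ and the following data, up to the preceding time: the activations, the ordinals and names attached to active coordinates, the commands on the channels in use, and which moves the active coordinates carried out.

At the limit, let p(η) name the result of applying to p₀(η), in order, the moves that η read. For active η use only those carried out. Apply a move only if it strengthens the condition. This gives a snapshot, with time as large as we wish.

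Starting from p^σ instead shows that the conditions s^{σ′}, for σ′ ≤ σ, are dense below s^σ. Since we can next write "activate η" on the channel of η, every coordinate of every run becomes active.

*Limits.* A descending sequence of fewer than μ snapshots has a limit, obtained from unions, suprema and greatest lower bounds.

*Restriction and pasting.* Let ξ ∈ I. From time i on, coordinates below ξ use only channels below ζ_ξ, and the other coordinates use only channels ≥ ζ_ξ. Since R is a product, (s↾ζ_ξ, ẋ_ξ, i, p↾ξ, I∩ξ) determines a snapshot σ↾ξ of length ξ.

Given τ ≤ σ↾ξ, we *paste* τ onto σ as follows. Use s^τ↾ζ_ξ and the data of τ below ξ, and the data of σ from ξ on. Fill the channels of the coordinates ≥ ξ with idle commands up to the time of τ.

*Advancing.* Suppose ξ ∈ I and σ decides the branches at ξ up to γ. Let a′ end-extend the stem a, with a′∖a ⊆ γ+1. Assume {ν}×J_ξ misses those branches for all ν ∈ a′∖a.

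Let ṙ name (a′,𝒞) if p(ξ) has the form (a,𝒞) and (a′,𝒞) ≤ (a,𝒞). Otherwise let it name p(ξ). At time i, write the move ṙ on channel ζ_ξ and idle commands on the other channels in use. The move is carried out. We get a snapshot with time i+1 and with ṙ in place of p(ξ).

Limits commute with restriction. Pasting or advancing at ξ commutes with restriction to active coordinates above ξ. We write σ[ξ] for the tuple (σ↾ξ, ζ_ξ, U̇_ξ, J_ξ).

Next, fix in W̄ a large regular χ and a well-order of H(χ). Fix an increasing sequence ⟨M_ν : ν < δ⟩ of elementary submodels of this structure. Each M_ν has size μ, is closed under sequences of length < μ, and contains ν, κ, V_δ, G↾δ and the iteration.

Let M be their union, and let e : δ → M be a bijection. Note that H(δ)^{W̄} ⊆ M. The *rank* of y ∈ M is the least ν with y ∈ M_ν. All choices below are made by the well-order.

By recursion on ξ < α, choose a ℙ_ξ-name for a club C_ξ ⊆ (μ,δ). Each ν ∈ C_ξ must equal N∩δ for an elementary submodel N of a sufficiently large H(χ′) of W̄[H_ξ]. This N must contain ξ, H_ξ, ⟨Ċ_η : η < ξ⟩ and all the objects just fixed. We then have the following *closure rule*.

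> Let ν ∈ C_ξ. Suppose y is definable in W̄[H_ξ] from these parameters, ordinals below ν, and members of M of rank < ν. If y is an ordinal below δ, then y < ν. If y ∈ M, then its rank is < ν. If |y| ≤ μ, the same conclusions hold for the members of y.

Let H ⊆ ℙ_β be generic over W̄, and let σ ∈ M be a snapshot of length β. Write a_ξ(σ) for the stem of p^σ(ξ)^{H_ξ}. Suppose that p^σ ∈ H and that A_ξ obeys C_ξ above a_ξ(σ) for every ξ ∈ I^σ. Then:

- σ is *good* if for each ξ ∈ I^σ there is ν ∈ C_ξ with rank σ[ξ] < ν ≤ min(A_ξ∖a_ξ(σ));
- σ is *tight of height γ* if for each ξ ∈ I^σ we have rank σ[ξ] ≤ γ = sup a_ξ(σ).

Tight snapshots are good. Short descending sequences of snapshots in M with p ∈ H have limits with p ∈ H. Pasting such snapshots preserves p ∈ H, and so does advancing from a_ξ(σ) to a longer initial segment of A_ξ.

Since M_γ is closed under short sequences, a limit of tight snapshots is tight. An idle step does not raise ranks.

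Call any snapshot σ *viable* if for each r ∈ H some extension of s^σ forces r ∈ g_β.

**7.6 Claim** For every β ≤ α, and for all choices of the generic filters and models above:

(1) good snapshots of length β are viable;

(2) R forces that g_β is generic for every run of length β.

**Proof:** We use induction on β.

*Step 1: shorter snapshots.* Let τ be viable, of length ξ < β. By (2) for ξ, we have p^τ ∈ H_ξ. Moreover, anything s^τ forces about W̄[g_ξ] is true of W̄[H_ξ]. Otherwise a member of H_ξ would force the opposite, and we could put it into g_ξ. We call this *transfer*.

Let 𝒪 be a set of extensions of τ whose R-components are dense below s^τ. Then 𝒪 has a viable member. To see this, consider the conditions r ∈ ℙ_ξ of the following two kinds:

- s^τ forces r ∉ g_ξ;
- for some τ′ ∈ 𝒪, every extension of r can be forced into g_ξ below s^{τ′}.

They form a dense set, since g_ξ is generic. The filter H_ξ meets it in a condition of the second kind. If τ, 𝒪 ∈ M, the viable member can be found in M, since the chain condition gives M[H_ξ]∩W̄ = M.

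It follows that a viable τ ∈ M has tight extensions of arbitrarily large height, with R-component in any given dense open set from M. First enter the dense set. Then take ω viable extensions τ_k. Choose increasing bounds γ_k that exceed, for η ∈ I^{τ_k}, the rank of τ_k[η], the stem a_η(τ_k), and a stem above which A_η obeys C_η. By genericity of g_ξ and transfer, we can make the stems of τ_{k+1} at these coordinates pass γ_k. The limit is tight.

By (1) for ξ, all this applies to σ↾ξ whenever σ↾ξ is good.

*Step 2: clearing a level.* Let σ be good, let ξ ∈ I^σ, and let γ ≥ ν₁ = min(A_ξ∖a_ξ(σ)). We find a good σ′ ≤ σ that *clears γ at ξ*. This means that for all j,c ∈ J_ξ it decides a node of ḃ_j, on a level below ν₁, that does not lie below (γ,c) in T_ξ.

For every viable τ ≤ σ↾ξ and j ∈ J_ξ, there is a level on which two viable extensions of τ decide ḃ_j differently. Otherwise, by Step 1 and transfer, the unique values would form a cofinal branch of T_ξ in W̄[H_ξ].

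List J_ξ×J_ξ as ⟨(j_t,c_t) : t < ρ⟩, with ρ < μ. Build tight snapshots τ_w ≤ σ↾ξ for w ∈ ^{≤ρ}2, descending along branches and taking limits at limit lengths. For w of length t, let τ_{w0} and τ_{w1} decide ḃ_{j_t} differently on some level ν_w.

This system has size ≤ μ and is definable from σ[ξ] in W̄[H_ξ]. By goodness and the closure rule, every ν_w is below ν₁. Choose w ∈ ^ρ2 so that the node decided at step t is not below (γ,c_t), and paste τ_w onto σ.

The result is tight below ξ. At each active ξ′ ≥ ξ, the whole system is definable from σ[ξ′]. So the closure rule preserves goodness there.

By transfer, any viable extension of σ′↾ξ that decides these branches up to γ keeps them off {γ}×J_ξ.

*Step 3: sweeps.* For good σ and γ < δ, the *γ-sweep* treats the members ξ of I^σ in increasing order, taking limits at limit stages. Let σ′ be the snapshot reached before ξ.

Paste onto σ′ the first tight extension of σ′↾ξ that decides the branches at ξ up to γ, and whose height exceeds γ and the suprema of the stems at all active coordinates below ξ. If γ > 0, then advance at ξ to A_ξ∩(γ+1). The sweep halts if one of these actions is impossible.

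Since the operations commute with restriction, everything up to the advance at ξ is computed in W̄[H_ξ] from σ[ξ] and γ. We use sweeps in two cases:

- γ = 0;
- σ is tight of height < γ, cf γ = μ, and γ is a limit point of A_ξ for every ξ ∈ I^σ.

In both cases the closure rule makes the snapshot good at ξ after ξ is treated. In the second case, use a point of C_ξ above γ and at most min(A_ξ∖(γ+1)). The snapshot is then tight below ξ, and at limit stages it is tight on all coordinates treated so far.

Thus the required tight extensions exist by Step 1. Only an advance can fail, and a completed sweep is good.

*Step 4: progress.* A good σ with I^σ ≠ ∅ has a tight extension whose height exceeds sup a_ξ(σ) for some ξ ∈ I^σ.

If I^σ has no maximum, the 0-sweep is such an extension.

Otherwise let ξ = max I^σ and ν₁ = min(A_ξ∖a_ξ(σ)). Clear ν₁ at ξ. Paste the first tight extension below ξ that has height > ν₁ and decides the branches at ξ up to ν₁. Then advance to a_ξ(σ)∪{ν₁}.

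By the closure rule, the new rank at ξ and the new height below ξ are less than a point of C_ξ that is at most the next member of A_ξ. So the result is good. Repeat this ω times. The lower heights and the added points interleave, so the limit is tight.

*Step 5: the heights are unbounded.* We show that a good snapshot with I ≠ ∅ has tight extensions of arbitrarily large height below δ.

Suppose not. By minimizing the supremum of the heights, we find a tight σ and γ < δ such that, below every tight σ′ ≤ σ, this supremum is γ. By Step 4 it is not attained. By taking limits, cf γ = μ. Fix ⟨γ_i : i < μ⟩ increasing, continuous and cofinal in γ.

Let ξ be active in a tight σ′ ≤ σ. Then γ is a limit point of A_ξ. Since A_ξ obeys C_ξ, the set A_ξ∩γ is ζ^ξ-safe for some ζ^ξ ≥ min(C_ξ∖(γ+1)). Fix a club of times witnessing this.

The γ-sweep of σ′ decides the branches at ξ up to γ, unless it halts earlier. Let Ψ_ξ(σ′[ξ]) consist of J_ξ and the second coordinates of the nodes of those branches on level γ. Let it be empty if the sweep halts earlier.

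For an ω-sequence v from e⁻¹[M_γ], let Φ_ξ(v) be the value of Ψ_ξ at the limit of the tuples e(v(k)). Let it be empty when this has no meaning.

The function Φ_ξ is definable from γ in W̄[H_ξ] and has size μ. So it belongs to H(δ)^{W̄}. By the choice of C_ξ, it has a ℂ_δ-name of set-theoretic rank below min(C_ξ∖(γ+1)). Thus **Φ_ξ has a ℂ_{ζ^ξ}-name in V_{ζ^ξ}.**

Now work in V, below a condition of ℂ_δ∗ℙ_β that forces the situation just described. Choose descending conditions r_k = (c_k,q̇_k), increasing times i_k, and names σ̇_k for descending tight extensions of σ, for k < ω, such that:

- r_{k+1} decides the active set of σ̇_k. For each ξ in it, r_{k+1} decides e⁻¹(σ̇_k[ξ]), the ordinal ζ^ξ, and a name Φ̇_ξ ∈ V_{ζ^ξ}.
- r_{k+1} forces that σ̇_{k+1} lies below snapshots that extend σ̇_k and clear γ at each such ξ. This is possible by Steps 2 and 4 and limits.
- r_{k+1} forces that the height of σ̇_{k+1} lies between γ_{i_k} and γ_{i_{k+1}}, and that the safety club of each such ξ meets (i_k,i_{k+1}).
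- The sequences in c_k have length < i_{k+1}.

Put i = sup i_k, and take a lower bound whose first component is c = ⋃c_k. It forces that the limit σ* of the σ̇_k is tight of height γ_i, and that i lies in all the safety clubs concerned.

For each ξ active in σ*, the decided indices form a sequence v_ξ ∈ V. The i-th entries of c are still undefined. For each ζ among the ζ^ξ, extend c so that its i-th entry at ζ is a name in V_ζ for

⋃{Φ̇_ξ(v_ξ) : ξ is active in σ* and ζ^ξ = ζ}.

Pass to a generic filter containing the resulting condition. There z_{ζ^ξ}(i) has size < μ and includes Ψ_ξ(σ*[ξ]). By safety and transfer, {ν}×J_ξ misses the branches decided at ξ by the γ-sweep of σ*, for every ν ∈ A_ξ∩[γ_i,γ). For ν = γ the same holds because γ was cleared.

By induction on ξ, the sweep never halts. Its result is good, and its stems at the coordinates active in σ* contain γ. Step 4 now gives a tight extension of σ of height ≥ γ, a contradiction.

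*Step 6: proof of (1).* Let σ be good and r ∈ H. If I^σ = ∅, write a move to a common extension of r and p^σ on the only channel.

Otherwise construct descending good snapshots σ_k ≤ σ, and descending r_k ∈ H below r, with r_k ≤ p^{σ_k}. By Step 5, we can arrange that for ξ ∈ I^{σ_k}, the condition r_{k+1}↾ξ forces the stem of p^{σ_{k+1}}(ξ) to include the stem of r_k(ξ).

Let σ_ω and r_ω be the limits. Then r_ω ≤ p^{σ_ω}, and at each active ξ, the condition r_ω↾ξ forces their stems to be equal.

Write "move r_ω" on every channel in use. By induction on η, we have r_ω↾η ∈ g_η, so the move strengthens the state at η. It adds no ordinal at an active coordinate, so it is carried out everywhere. Hence r_ω ∈ g_β. As g_β is upward closed, r ∈ g_β.

*Step 7: proof of (2).* Given a condition forcing that ẋ is a run, extend it to a snapshot σ. Choose the models with σ ∈ M₀. Strengthen p^σ by adding Ċ_ξ to its set of clubs at each ξ ∈ I^σ, and let H contain this condition.

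Then σ is good, hence viable. Since H meets every dense set of W̄, an extension of s^σ forces g_β to meet any prescribed one.

Suppose also that s^σ forces that r and r′ have entered g_β by the time of σ. By transfer, p^σ(η)^{H_η} extends both r(η)^{H_η} and r′(η)^{H_η} for every η < β. A condition of H below p^σ that forces this extends both r and r′.

So g_β is upward closed, its members are pairwise compatible, and it meets all dense sets. It is therefore a generic filter. ⊣ 7.6, 7.4

**7.7 Fact** For every y ∈ H(κ^{+3}) there are an inaccessible δ ∈ (μ,κ), a model X ≺ H(δ^{+3}) with V_δ∪{δ} ⊆ X, and an elementary π : X → H(κ^{+3}), such that π fixes V_δ pointwise, π(δ) = κ, and y ∈ ran π.

**Proof:** Take N ≺ H(κ^{+3}) of size κ containing V_κ∪{κ,y}. Take a surjection f : V_κ → N with f((0,v)) = v for v ∈ V_κ, f(1) = κ and f(2) = y. Let B ⊆ V_κ code the elementary diagram of N, pulled back by f.

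Consider the statement that κ is inaccessible and that B is so obtained from an elementary submodel of H(κ^{+3}), by a map with the first two properties. This is a statement of finite order over (V_κ,∈,B). Reflect it to some δ > μ, with witness f′. Put X = ran f′ and π(f′(v)) = f(v). ⊣ 7.7

**Proof of 7.2:** Return to the iteration in W, and assume 7.2 below α. Let p ∈ ℙ_α. Apply 7.7 to a ℂ-name for a tuple containing p, the iteration up to α, and any further objects we wish to capture. Lift π to X̄ = X[G↾δ].

The preimage ⟨ℙ̄_η : η ≤ ᾱ⟩ of the iteration satisfies the assumptions of 7.3 in W̄ = V[G↾δ]. Also ᾱ ⊆ X.

We define m ∈ ℙ_α with support in π[ᾱ], together with names for the inputs of a run that starts from π⁻¹(p). We maintain, for η ≤ ᾱ:

(∗) m↾π(η) forces that π[g_η∩X̄] ⊆ H_{π(η)}.

Let η < ᾱ and ξ = π(η), and work in W[H_ξ] with m↾ξ ∈ H_ξ. By induction, the run constructed so far belongs to W. By 7.4, g_η is generic over W̄. By (∗) and the chain condition, π lifts to X̄[g_η].

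Put U_η = T_ξ↾(δ+1). This tree belongs to W, and U_η↾δ is the tree named at η, evaluated by g_η. Choose an inaccessible ζ_η < κ above δ and the earlier ones, such that:

- the run so far and U_η belong to V[G↾ζ_η];
- ζ_η ≥ min(π(C)∖(δ+1)) for every club C ⊆ δ in X̄[g_η].

This extends the run. Let (a_i,𝒞_i), i < μ, be the states of η, and put a = ⋃a_i. By 7.4, a is cofinal in δ and η becomes active.

The sequence of the ordinals sup a_i is continuous. Once η is active, every set J read on channel ζ_η is respected by all later additions to the stem. Hence a is ζ_η-safe. Let m(ξ) name

(a∪{δ}, {π(C) : C ∈ X̄[g_η] and C ∈ 𝒞_i for some i}).

Suppose some state extends (b,𝒞) ∈ X̄[g_η]. Then m(ξ) extends π(b,𝒞). Below δ this follows by elementarity, and at δ it follows from safety and the choice of ζ_η.

Now let η ≤ ᾱ and r ∈ X̄. A condition below m↾π(η) that forces r ∈ g_η extends π(r), coordinate by coordinate. This proves (∗), and in particular m ≤ p.

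Repeat the construction ω times, obtaining p ≥ m₀ ≥ m₁ ≥ ⋯ and embeddings π_k. Let the range of π_{k+1} contain m_k, the set α∩ran π_k, and the sequence of names for the inputs of the k-th run. Let q be the greatest lower bound of the m_k.

We claim, by induction on ξ < α, that q↾ξ decides the input of the k-th run at π_k⁻¹(ξ), for every k with ξ ∈ ran π_k.

That input has a ℙ_ξ-name in the range of π_{k+1}, and it is forced to belong to W. By the induction hypothesis, the (k+1)-st run below π_{k+1}⁻¹(ξ) has been decided. Its filter is generic, by 7.4. By the chain condition, that filter contains a condition in the domain of π_{k+1} whose image decides the name. By (∗), q↾ξ forces this image into H_ξ. This proves the claim.

So q determines all the runs as elements of W, and q↾ξ determines the stem of each m_k(ξ). Thus q is a flat extension of p.

Finally, let ḟ be a name for a μ-sequence of ordinals, which by the chain condition just obtained we may take to be a name for a μ-sequence from κ. Put ḟ in the range of π₀. The full run for π₀ lies in W, so its filter is generic by 7.4. By (∗), q decides every value of ḟ. ⊣ 7.2, 7

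**8. Problem** (1) Assume GCH, and suppose two stationary sets of ordinals of countable cofinality below ω₂ have no common reflection point. Must there be a Souslin tree on ℵ₂? This is Problem 7(2) of [KjSh].

(2) Does a weakly compact cardinal suffice for Theorem 7?

(3) Does GCH together with the absence of ℵ₁-complete Souslin trees on ℵ₂ imply ♦(ω₁)? By Corollary 5, it implies that ω₁ carries a club diamond.

**References**

[AG] D. Asperó and M. Golshani, *The special Aronszajn tree property at ℵ₂ and GCH*, preprint, arXiv:1809.07638.

[BR] A. M. Brodsky and A. Rinot, *More notions of forcing add a Souslin tree*, **Notre Dame J. Formal Logic** 60 (2019), arXiv:1607.07033.

[DeJo] K. J. Devlin and H. Johnsbråten, **The Souslin Problem**, Lecture Notes in Math. 405, 1974.

[G] J. Gregory, *Higher Souslin trees and the generalized continuum hypothesis*, **J. Symbolic Logic** 41 (1976), 663–671.

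[HRY] Y. Hayut, A. Rinot and Z. You, *More notions of forcing add a square*, preprint, arXiv:2607.23637.

[KjSh] M. Kojman and S. Shelah, *μ-complete Souslin trees on μ⁺*, arXiv:math/9209204.

[LvSh] R. Laver and S. Shelah, *The ℵ₂-Souslin hypothesis*, **Trans. Amer. Math. Soc.** 264 (1981), 411–417.

[R1] A. Rinot, *Higher Souslin trees and the GCH, revisited*, **Adv. Math.** 311 (2017), 510–531.

[R2] A. Rinot, *Souslin trees at successors of regular cardinals*, **Math. Logic Quarterly** 65 (2019), arXiv:1812.08743.

[R3] A. Rinot, *Jensen's diamond principle and its relatives*, arXiv:0911.2151.

[Sh 922] S. Shelah, *Diamonds*, **Proc. Amer. Math. Soc.** 138 (2010), 2151–2161.

[Sh-f] S. Shelah, **Proper and Improper Forcing**, second edition, Springer, 1998.
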